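\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{exs}[thm]{Examples}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathcal A}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}_p}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\holim}{\operatorname*{holim}}
\newcommand{\sm}{\wedge}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title[Long Steenrod operations need many cells]{Long Steenrod operations need exponentially many cells}
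\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Suppose that an admissible Steenrod operation of length $L$ is nonzero on a class of degree $d$ in the mod $p$ cohomology of a space. We prove that the cohomology is then nonzero in at least $2^{L/C}$ different degrees, where $C$ depends only on $p$ and $d$. Consequently, the cohomology of a space is either locally finite over the Steenrod algebra, or is nonzero in at least $D^{\epsilon}$ of the first $D$ degrees. This takes the realization theorem of Kuhn, Schwartz, and Gaudens from modules of polylogarithmic growth to all modules of subpolynomial growth. The proof works at all primes, applies to finite complexes, and makes no use of Lannes' $T$--functor.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{intro}

This paper is about how sparse the cohomology of a space can be. Let $\A$ be the mod $p$ Steenrod algebra. An unstable $\A$--module can be infinite and yet vanish in almost all degrees: when $p=2$, the free unstable module $F(1)$ lives in degrees $1,2,4,8,\dots$. One expects that topology forces such gaps to be filled in, and we ask how much filling is needed.

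N.~Kuhn \cite{k1} conjectured that if $H^*(X)$ is finitely generated over $\A$, then it is finite. Using Adams' theorem on the Hopf invariant, he proved this under a hypothesis on the Bockstein. L.~Schwartz \cite{s98} removed the hypothesis when $p=2$, by showing that certain finite modules with three widely separated layers cannot be realized. Kuhn \cite{k2} sharpened that theorem using the Goodwillie tower of $\Sigma^\infty\Omega^nX$, a method taken up at odd primes in \cite{bhrs}. The conjecture was proved at all primes by G.~Gaudens and Schwartz \cite{gs}. They obtained it in a strong form, known earlier for $p=2$ \cite{s01,dg}: if $H^*(X)$ has finite Krull filtration, then it is locally finite. Here a module is \emph{locally finite} if each element generates a finite submodule.

In terms of size, these results exclude modules whose dimension up to degree $D$ grows like a power of $\log D$. The cohomology of $B\Z/p$ grows like $D$. The difference between the two is exponential.

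In one case it is easy to see where the truth lies. Let $p=2$ and $x\in H^1(X)$, and suppose that $Sq^{2^{L-1}}\cdots Sq^2Sq^1x\neq0$. This class is $x^{2^L}$, so all of $x,x^2,x^3,\dots,x^{2^L}$ are nonzero. The argument fails as soon as the operations are not cup squares, since all products may vanish. Our main theorem says that an exponential bound holds anyway.

Recall that an \emph{admissible monomial of length $L$} is an operation
$$Sq^{j_L}\cdots Sq^{j_1}\qquad\text{or}\qquad \beta^{\epsilon_L}P^{j_L}\cdots\beta^{\epsilon_1}P^{j_1}\beta^{\epsilon_0},$$
with $j_1\geq1$ and $j_{l+1}\geq pj_l+\epsilon_l$. (All $\epsilon_l$ are $0$ if $p=2$.)

\begin{thm}\label{main}
Let $X$ be a space, let $x\in H^d(X)$ with $d\geq1$, and let $C=6000\,(pd)^6$. Suppose that $\theta x\neq0$, where $\theta$ is an admissible monomial of length $L$.

\smallskip
\noindent{\bf (a)} \ There are at least $2^{L/C}$ degrees $i\leq|\theta x|$ with $H^i(X)\neq0$.

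\smallskip
\noindent{\bf (b)} \ More generally, for each $0\leq l\leq L$, these degrees meet at least $2^{(L-l)/C}$ of the intervals $[jp^l,(j+1)p^l)$, $j\geq 0$.
\end{thm}

No finiteness hypothesis is made on $X$, and no restriction is placed on the dimensions of the nonzero groups. Part (b) says that the extra degrees cannot be gathered into a few clusters, at any scale.

Let $\nu_X(D)$ be the number of degrees $i\leq D$ with $H^i(X)\neq0$.

\begin{cor}\label{growth}
If $H^*(X)$ is not locally finite, then there is an $\epsilon>0$ such that $\nu_X(D)\geq D^{\epsilon}$ for all large $D$.
\end{cor}

Kuhn's original conjecture follows at once. So does an extension of H.~Miller's theorem \cite{miller} to infinite complexes, under a hypothesis that refers only to the dimensions of the cells.

\begin{cor}\label{sullivan}
Let $X$ be simply connected, with $H^*(X)$ of finite type. If $\liminf_{D\to\infty}\log\nu_X(D)/\log D=0$, then $\Map_*(B\Z/p,X)$ is weakly contractible.
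\end{cor}

For finite complexes, we learn that the distance an operation can jump from degree $d$ is at most polynomial in the number of cells.

\begin{cor}\label{finite}
If $H^*(X)$ is nonzero in only $\nu$ degrees, then every Steenrod operation of degree at least $(d+1)\,\nu^{C\log_2p}$ vanishes on $H^d(X)$.
\end{cor}

Here is the idea of the proof. Let $n=p^m$. The last $m$ factors of $\theta$ are computed by an $n$--fold power operation. We factor this operation through a diagram of $n$--fold smash products of Eilenberg--Moore constructions, in which the factors have been made highly connected to $n$ \emph{different} extents $p^{a_1},\dots,p^{a_n}$. We show that
\begin{itemize}
\item since $\theta x\neq 0$, one of these smash products must have a nonzero $\Ext$ group into $H^*(X)$, in cohomological degree $O(n)$,
\item such a group can only involve degrees obtained from $p^{a_1}+\dots+p^{a_n}$ by adding $O(n)$ more powers of $p$, up to a small shift, and
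\item a given degree arises in this way from at most $2^{O(n)}$ sets $\{a_1,\dots,a_n\}$.
\end{itemize}
There is a great deal of freedom in the choice of the $a_i$, and choosing them at random gives the theorem.

\begin{exs}
Let $p=2$.

The space $\mathbb RP^{2^L}$ shows that the bound in the theorem cannot be better than exponential.

Algebra alone gives only a linear bound. The quotient of $\Sigma F(1)$ in degrees at most $2^L+1$ is the augmentation ideal of an unstable algebra with trivial products. It has dimension $L+1$, and supports an admissible monomial of length $L$ on a class of degree $2$.

Let $M$ be any nonzero finite unstable module, let $\Phi$ be the doubling functor, and consider
$$\Sigma M\otimes\bigoplus_{n\geq1}\Phi^{n^2}\bigl(F(1)^{\otimes n}\bigr).$$
This is nonzero in only $2^{O(\sqrt L\log L)}$ degrees below $2^L$, so it is not the reduced cohomology of a space. Already the first nonzero layer of its nilpotent filtration has infinite Krull filtration, which puts it outside the scope of the nonrealization theorems in \cite{gaudens,gs,cgps}. More generally, a space has locally finite cohomology if it has cells only in dimensions $i$ whose binary expansions contain $o(\log i)$ ones.
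\end{exs}

\begin{rems}
{\bf (a)} The theorems of \cite{s98,k2} concern an operation of length two on a class of large degree. Ours concerns a long operation on a class of fixed degree. It says nothing about short operations, and in particular nothing about the Local Realization Conjecture of \cite{k1,k2}.

{\bf (b)} Corollary \ref{growth} does not formally imply the strong form of the conjecture proved in \cite{gs}, since a module of finite Krull filtration may contain a large locally finite part. The last example shows that it does not follow from that result either.

{\bf (c)} Binary digits have a long history in this subject. They appear in Schwartz' description of the Krull filtration \cite{s94}, and in R.~Wood's theorem \cite{wood} on the degrees of $\A$--module generators of a polynomial algebra. Proposition \ref{digits} is a statement of Wood's type for higher $\Ext$ groups. It is proved by induction over Frobenius kernels, a standard device for algebraic groups \cite{jantzen}. The use of the Eilenberg--Moore spectral sequence for these problems is due to Schwartz \cite{s98}, though we apply it to an Eilenberg--MacLane space rather than to $X$.

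{\bf (d)} We have not tried to optimize $C$, and our method does not give the best exponent in Corollary \ref{growth}. We expect the following, but cannot prove it.

\begin{conj}
If $H^*(X)$ is not locally finite, then there is a $c>0$ such that $\sum_{i\leq D}\dim H^i(X)\geq cD$ for all $D$.
\end{conj}
\end{rems}

\begin{notation}
Homology and cohomology have coefficients in $\F$, and $H=H\F$. We let $\kappa=1$ if $p=2$, and $\kappa=2$ if $p$ is odd. For $w\geq0$, $\alpha(w)$ is the sum of the base $p$ digits of $w$. This is the least number of powers of $p$ with sum $w$, so $\alpha$ is subadditive. Comodules are graded left comodules, bounded below and of finite type. For a comodule $N$ over a Hopf algebra $\Gamma$, we write $\Ext^{s,t}_\Gamma(N)$ for $\Ext^{s,t}_\Gamma(\F,N)$.
\end{notation}

In \S\ref{EM} we introduce the building blocks of our diagrams and describe their homology. In \S\ref{vanishing} we locate the $\Ext$ groups of tensor products of these, and in \S\ref{stagger} we construct the diagrams. Theorem \ref{main} is then proved in \S\ref{proof}. Two algebraic lemmas are proved in Appendix \ref{lemmas}, and the corollaries in Appendix \ref{cors}.

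\section{The truncated Eilenberg--Moore construction}\label{EM}

\subsection{Polynomial comodules}

Let $\A_*$ be the dual Steenrod algebra \cite{milnor}, and let $P_*=\F[\xi_1,\xi_2,\dots]$, with $|\xi_i|=\kappa(p^i-1)$. If $p=2$ then $P_*=\A_*$. If $p$ is odd then $P_*$ is both a sub Hopf algebra of $\A_*$ and its quotient by the $\tau_i$. We regard $\A_*$--comodules as $P_*$--comodules by means of the quotient map. No signs are involved in tensor products of $P_*$--comodules.

Let $V$ be the $P_*$--comodule with basis $e_0,e_1,\dots$, where
$$|e_i|=\kappa p^i,\qquad \psi(e_i)=\sum_{l\leq i}\xi_{i-l}^{p^l}\otimes e_l.$$
Let $\Phi$ be the Frobenius twist on $P_*$--comodules: it multiplies degrees by $p$, and raises the coefficients of the coaction to the $p$th power. Thus
$$V/\langle e_0,\dots,e_{a-1}\rangle\simeq\Phi^aV.$$

By a \emph{functor of degree $k$} we mean a homogeneous strict polynomial functor of degree $k$ over $\F$, in the sense of \cite{fs}. Examples are $S^k$ and $\Lambda^k$, and the Frobenius twist $I^{(1)}$, which has degree $p$. Such a functor $F$ can be applied to a $P_*$--comodule $N$. We have $F(\Phi N)=\Phi F(N)$ and $I^{(1)}(N)=\Phi N$. A finite filtration of $N$ induces a finite filtration of $F(N)$, with associated graded comodule $F(\operatorname{gr}N)$.

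\begin{defn}
Let $a\geq1$. A $P_*$--comodule is \emph{$(a,\ell)$--pinned} if it has a finite filtration in which each quotient has one of the forms

\smallskip
\noindent(i) \ $\Sigma^uF(\Phi^aV)$, with $F$ of degree between $1$ and $\ell$,

\smallskip
\noindent(ii) \ $\Sigma^{u+\kappa p^a}\F$,

\smallskip
\noindent where in both cases $u\geq0$ and $\alpha(u)\leq\ell$.
\end{defn}

\subsection{The construction}

Fix $d\geq1$. Let $K$ be the standard simplicial abelian group model of $K(\Z/p,d+1)$. It has finitely many simplices in each dimension, and only the basepoint in dimensions at most $d$. Let $K^\bullet$ be its cobar construction \cite{rector}. This is the cosimplicial based space with $K^q=K^{\times q}$, whose cofaces are given by diagonals and basepoint inclusions. It is natural for based maps of $K$, and $\Tot K^\bullet=\Omega K$.

\begin{defn}
For $a\geq1$, let $K_a^\bullet$ be the quotient of $K^\bullet$ by its levelwise $(\kappa p^a-1)$--skeleton. Let $M(a,k)$ be the $\A_*$--comodule $\pi^k\tilde H_*(K_a^\bullet)$.
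\end{defn}

There are quotient maps $K^\bullet\ra K_1^\bullet\ra K_2^\bullet\ra\cdots$. Since $K^0$ is a point, $M(a,0)=0$.

\begin{prop}\label{pinned}
For $k\geq1$, $M(a,k)$ is $(a,4dk)$--pinned.
\end{prop}

We need the following form of the calculations of Serre and Cartan. See Appendix \ref{lemmas} for a proof.

\begin{lem}\label{primitives}
Let $\Pi\subset H_*(K)$ be the comodule of coalgebra primitives. If $p=2$, then $\Sigma^{-1}\Pi\simeq S^d(V)$. If $p$ is odd, then the $P_*$--comodule $\Sigma^{-1}\Pi$ has a finite filtration with quotients
$$\Sigma^{d+\epsilon-i-2j}\Lambda^i(\Phi V)\otimes S^j(\Phi V),\qquad \epsilon\in\{0,1\},\quad i+2j\leq d.$$
\end{lem}

\begin{proof}[Proof of Proposition \ref{pinned}]
Call a $P_*$--comodule \emph{$\ell$--small} if it has a finite filtration with quotients $\Sigma^uF(\Phi^aV)$, where $F$ has degree between $0$ and $\ell$, and $u$ is a sum of at most $\ell$ powers of $p$, each less than $p^a$. Both $V$ and $\Phi V$ are $\kappa$--small. The tensor product of an $\ell$--small and an $\ell'$--small comodule is $(\ell+\ell')$--small. A functor $F$ of degree $k$ takes an $\ell$--small comodule $N$ to a $k\ell$--small one, as one sees by decomposing $F(\operatorname{gr}N)$ according to multidegree. By the lemma, $\Sigma^{-1}\Pi$ is therefore $(2d+1)$--small. When $p$ is odd, so are its even and odd parts.

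Let $N=\pi^kH_*(K^\bullet)=\Ext^k_{H^*(K)}(\F,\F)$. The product on the cobar complex is a comodule map, and $H^*(K)$ is free as a graded commutative algebra. Thus
$$N\simeq\Lambda^k(\Pi)\ \text{ if }p=2,\qquad N\simeq\bigoplus_i\Lambda^i(\Pi_{\rm even})\otimes S^{k-i}(\Pi_{\rm odd})\ \text{ if $p$ is odd}.$$
It follows that $\Sigma^{-k}N$ is $k(2d+1)$--small. Since $2d+2\leq4d$, $N$ is $4dk$--small, by a filtration in which every quotient has $u\geq1$.

The comodule $M(a,k)$ vanishes below degree $\kappa p^a$, and the map $N\ra M(a,k)$ is an isomorphism above that degree. The part of $M(a,k)$ in degree $\kappa p^a$ is a subcomodule, and is a finite sum of comodules of the form (ii), with $u=0$. The quotient by this part is $N/N_{\leq\kappa p^a}$, which we give the filtration induced from $N$.

A filtration quotient $\Sigma^uF(\Phi^aV)$ of $N$ with $F$ of positive degree lies entirely above degree $\kappa p^a$, because $u\geq1$. It is thus unchanged, and has the form (i). The remaining quotients are sums of copies of $\Sigma^u\F$, and survive only if $u>\kappa p^a$. Now a sum of powers of $p$, each less than $p^a$ and with total at least $p^a$, has a subsum equal to $p^a$: add the terms in decreasing order. Using this $\kappa$ times gives $\alpha(u-\kappa p^a)\leq4dk$, so $\Sigma^u\F$ has the form (ii).
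\end{proof}

\section{Some vanishing results for $\Ext$}\label{vanishing}

The goal of this section is the next theorem. For the application, it is essential that the bound be linear in $\ell$ and $j$, and independent of the $a_v$.

\begin{thm}\label{ext}
For $1\leq v\leq n$, let $N_v$ be an $\A_*$--comodule that is $(a_v,\ell_v)$--pinned, and let $\ell=\sum\ell_v$. Suppose that $\Ext_{\A_*}^{j,t}(N_1\otimes\dots\otimes N_n)\neq0$. Then, for some $0\leq i\leq j$, we have $t+i\geq\kappa\sum p^{a_v}$ and
$$\alpha\Bigl(t+i-\kappa\sum_vp^{a_v}\Bigr)\leq(4p+1)\ell+6p^2j.$$
\end{thm}

We work out the internal degree one digit at a time. Let $\bar P_*=P_*/(\xi_1^p,\xi_2^p,\dots)$ and $P'_*=\F[\xi_1^p,\xi_2^p,\dots]$. These are the coordinate rings of the Frobenius kernel of the group scheme $\operatorname{Spec}P_*$, and of the quotient by this kernel. There is a Hochschild--Serre spectral sequence \cite[I.6.6]{jantzen}
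\begin{equation}\label{HS}
\Ext_{P'_*}^{s-j}\bigl(\Ext^j_{\bar P_*}(N)\bigr)\Longrightarrow\Ext^s_{P_*}(N),
\end{equation}
and $\Ext_{P'_*}^{s,pt}(\Phi N)=\Ext_{P_*}^{s,t}(N)$.

\begin{lem}\label{kernel}
Let $F$ be a functor of degree $k$. The $P'_*$--comodule $\Ext^j_{\bar P_*}(F(V))$ has a finite filtration with quotients
$$\Sigma^{\kappa(k-k')}F_{j,k'}(\Phi V),\qquad0\leq k'\leq k+pj,$$
where $F_{j,k'}$ is a functor of degree $k'$. Furthermore, $F_{0,k}$ is either zero or of the form $F''\circ I^{(1)}$, with $F''$ of degree $k/p$.
\end{lem}

This is proved in Appendix \ref{lemmas}. The last statement is what makes the next induction work. It shows that a functor of positive degree cannot be carried past a digit without losing degree or using up cohomological degree.

\begin{prop}\label{digits}
Let $N=\bigotimes_{a\geq0}F_a(\Phi^aV)$ be a finite tensor product, where $F_a$ has degree $k_a$, and let $k=\sum k_a$. Suppose that $\Ext_{P_*}^{s,\kappa w}(N)\neq0$. Then $w\geq\sum k_ap^a$, and for all integers $0\leq u_a\leq k_a$,
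$$\alpha\Bigl(w-\sum_au_ap^a\Bigr)\leq2pk+3p^2s.$$
\end{prop}

\begin{proof}
The first claim holds because $N$ vanishes below degree $\kappa\sum k_ap^a$. We prove the second by induction on $w+s$. It is trivial if $w=0$, so assume $w>0$.

Write $F=F_0$ and $N=F(V)\otimes\Phi N'$, where $N'=\bigotimes_{a\geq1}F_a(\Phi^{a-1}V)$. As $\bar P_*$ coacts trivially on $\Phi N'$, we have
$$\Ext^j_{\bar P_*}(N)=\Ext^j_{\bar P_*}(F(V))\otimes\Phi N'.$$
By (\ref{HS}) and Lemma \ref{kernel}, there exist $j\leq s$, $k'\leq k_0+pj$, and $w'$ with
\begin{equation}\label{step}
\Ext_{P_*}^{s-j,\kappa w'}\bigl(F_{j,k'}(V)\otimes N'\bigr)\neq0\quad\text{and}\quad w=k_0-k'+pw'.
\end{equation}
Since $w'\geq k'$, we have $w\geq w'$. If $j=0$, then $k'\leq k_0$, so $w\geq pw'$ and $w>w'$. In either case the inductive hypothesis applies to (\ref{step}).

Let $z=w'-\sum_{a\geq1}u_ap^{a-1}$ and $c=k_0-k'-u_0$. Then
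$$w-\sum_au_ap^a=c+pz,\qquad -k'\leq c\leq k_0-k'.$$
Let $b=2pk+3p^2s$ be the bound we want, and let $b'=b-2p(k_0-k')-3p^2j$. The inductive hypothesis gives
$$\alpha(z-u')\leq b'\quad\text{for all }0\leq u'\leq k'.$$

\emph{Case 1: $j>0$ or $k'<k_0$.} Using $k'\leq k_0+pj$, we see that
$$b-b'\geq\max(k_0-k',\,p).$$
If $c\geq0$, then $\alpha(c+pz)\leq c+b'\leq b$. If $c<0$, write $c=e-pu'$ with $0\leq e<p$ and $0\leq u'\leq k'$. Then $\alpha(c+pz)=e+\alpha(z-u')\leq b$.

\emph{Case 2: $j=0$ and $k'=k_0=0$.} Here $c=0$ and $b'=b$, and we are done.

\emph{Case 3: $j=0$ and $k'=k_0>0$.} By Lemma \ref{kernel}, $F_{j,k'}(V)=F''(\Phi V)$, where $F''$ has degree $k''=k_0/p<k_0$. We apply the inductive hypothesis to (\ref{step}) with the comodule written as $F''(\Phi V)\otimes N'$. The total degree of the functors is now at most $k-1$, so
$$\alpha(z-pu'')\leq b-2p\quad\text{for all }0\leq u''\leq k''.$$
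Write $c=-u_0=e-p^2u''$, with $0\leq e<p^2$ and $0\leq u''\leq k''$. Then
$$\alpha(c+pz)\leq\alpha(e)+\alpha(z-pu'')\leq2(p-1)+b-2p\leq b.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
Let $N=\bigotimes N_v$. We first claim that, for some $0\leq i\leq j$,
\begin{equation}\label{toP}
\Ext_{P_*}^{j-i,\,t+i}\bigl(S^i(V)\otimes N\bigr)\neq0.
\end{equation}
If $p=2$, take $i=0$. If $p$ is odd, let $E_*=\Lambda(\tau_0,\tau_1,\dots)=\A_*\square_{P_*}\F$. The Koszul complex with terms $E_*\otimes\Sigma^{-i}S^i(V)$, and with differential sending $\tau_l$ to $e_l$, is a resolution of $\F$ by $\A_*$--comodules. Tensor it with $N$. The claim follows from the resulting spectral sequence and the change of rings isomorphism $\Ext_{\A_*}(E_*\otimes-)=\Ext_{P_*}(-)$.

Now (\ref{toP}) still holds with $N$ replaced by some quotient of the tensor product filtration. Such a quotient has the form
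$$\Sigma^{u+\kappa\sum_{v\notin I}p^{a_v}}\bigotimes_{v\in I}F_v(\Phi^{a_v}V),$$
where $I\subseteq\{1,\dots,n\}$, $\alpha(u)\leq\ell$, and the $F_v$ have positive degrees with sum at most $\ell$. Thus
$$t+i=u+\kappa\sum_{v\notin I}p^{a_v}+\kappa w,$$
where, by Proposition \ref{digits}, $w\geq\sum_{v\in I}p^{a_v}$ and
$$\alpha\Bigl(w-\sum_{v\in I}p^{a_v}\Bigr)\leq2p(\ell+i)+3p^2(j-i)\leq2p\ell+3p^2j.$$
Since $\kappa\leq2$, the theorem follows.
\end{proof}

\section{Staggering the total power operation}\label{stagger}

Throughout this section, $X$, $x$, $d$, $\theta$, and $L$ are as in Theorem \ref{main}. We let $\rho=(p-1)(d-1)$. We write $X_+$ also for the suspension spectrum of $X_+$, and $\otimes$ for the smash product of $H$--modules.

\subsection{Lower indices}

Let $D_i:H^e(X)\ra H^{pe-i}(X)$ be the operation associated to the generator of $H_i(B\Z/p)$. If $p=2$, then $Sq^j=D_{e-j}$. If $p$ is odd, then $\beta^\epsilon P^j$ is a unit multiple of $D_{(p-1)(e-2j)-\epsilon}$. See \cite{may}.

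Let $x_0=\beta^{\epsilon_0}x$, and for $1\leq l\leq L$ let $x_l$ be $Sq^{j_l}x_{l-1}$ or $\beta^{\epsilon_l}P^{j_l}x_{l-1}$. Thus $x_L=\theta x$, and all the $x_l$ are nonzero.

\begin{lem}\label{indices}
For $1\leq l\leq L$, $x_l$ is a unit multiple of $D_ix_{l-1}$ for some $0\leq i\leq\rho$, and $\kappa p^l\leq|x_l|\leq(d+1)p^l$.
\end{lem}

\begin{proof}
Let $t_l=|x_{l-1}|-\kappa j_l$. The index in question is $i=(p-1)t_l-\epsilon_l$, which is nonnegative as $x_l\neq0$. We have $t_1\leq d-1$, and admissibility gives
$$t_{l+1}=t_l+\kappa pj_l+\epsilon_l-\kappa j_{l+1}\leq t_l.$$
So $i\leq\rho$. Finally, $|x_l|\leq p|x_{l-1}|$, and $|x_l|\geq\kappa pj_l\geq\kappa p^l$.
\end{proof}

\subsection{A poset}

Let $Z_1=\{0,\dots,\rho\}\times\Z/p$, ordered so that $(k,g)<(k',g')$ exactly when $k<k'$. Its realization $|Z_1|$ is the join of $\rho+1$ copies of $\Z/p$. This is a free $\Z/p$--complex of dimension $\rho$ which is $(\rho-1)$--connected.

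Let $G_0$, $T_0$, and $Z_0$ be single points, and define
$$G_m=(G_{m-1})^p\rtimes\Z/p,\qquad T_m=\Z/p\times T_{m-1},\qquad Z_m=Z_1\times(Z_{m-1})^p.$$
Let $n=p^m$. The iterated wreath product $G_m$ permutes the $n$--element set $T_m$, and acts freely on the poset $Z_m$. The dimension of $|Z_m|$ is
$$\rho(1+p+\dots+p^{m-1})=(d-1)(n-1).$$

\begin{lem}\label{heights}
There is a function $\phi:Z_m\times T_m\ra\{0,1,\dots,pdn-1\}$ with the following properties.

\smallskip
\noindent(i) \ $\phi(g\sigma,gv)=\phi(\sigma,v)$ for all $g\in G_m$.

\smallskip
\noindent(ii) \ If $\sigma\leq\tau$, then $\phi(\sigma,v)\leq\phi(\tau,v)$.

\smallskip
\noindent(iii) \ For each $\sigma$, the $n$ numbers $\phi(\sigma,v)$ are distinct.
\end{lem}

\begin{proof}
Let $\phi=0$ when $m=0$. For $\sigma=((k,g),(\sigma_h)_{h\in\Z/p})\in Z_m$, let
$$\phi(\sigma,(h,v))=\langle h-g\rangle+pk+p\,\phi(\sigma_h,v),$$
where $\langle h-g\rangle\in\{0,\dots,p-1\}$ represents $h-g$. Properties (i) and (ii) follow by induction. So does (iii), because the residue of $\phi(\sigma,(h,v))$ mod $p$ determines $h$. The values of $\phi$ are at most
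$$(p\rho+p-1)(n-1)/(p-1)<pdn.\qedhere$$
\end{proof}

Given $y\in H^e(X)$, the $G_m$--equivariant composite
$$X_+\ra(X_+)^{\sm n}\xrightarrow{y^{\sm n}}(\Sigma^eH)^{\otimes n}$$
defines Steenrod's total power, restricted to $|Z_m|/G_m$:
$$\mathcal P_m(y):X_+\ra F_{G_m}\bigl(|Z_m|_+,(\Sigma^eH)^{\otimes n}\bigr).$$

\begin{lem}\label{power}
If $\mathcal P_m(y)$ is null, then $D_{i_m}\cdots D_{i_1}y=0$ whenever all the indices are at most $\rho$.
\end{lem}

\begin{proof}
Let $R$ be the commutative $H$--algebra $F(X_+,H)$. For an $H$--module $W$, let $\mathcal DW=|Z_1|_+\sm_{\Z/p}W^{\otimes p}$. The $m$th iterate of this functor is $|Z_m|_+\sm_{G_m}W^{\otimes n}$. The map $\mathcal P_m(y)$ is adjoint to the map $\mu_m:\mathcal D^m(\Sigma^{-e}H)\ra R$, where $\mu_0=y$, and $\mu_m$ is $\mathcal D\mu_{m-1}$ followed by the structure map $\mathcal DR\ra R$.

For $i\leq\rho$, $H_i(|Z_1|/(\Z/p))$ maps onto $H_i(B\Z/p)$. By naturality, if $z$ is in the image of $\pi_*\mu_{m-1}$, then $D_iz$ is in the image of $\pi_*\mu_m$. The lemma follows by induction.
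\end{proof}

\subsection{The diagram}

We can now show that $H^*(X)$ is nonzero in one of the degrees located by Theorem \ref{ext}.

\begin{prop}\label{detect}
Let $n=p^m$, and let
$$c:\{0,\dots,pdn-1\}\ra\{1,\dots,L-m\}$$
be strictly increasing. Then there are an $n$--element subset $S$ of the image of $c$, and integers $j\geq0$, $k_a\geq1$ for $a\in S$, and $s,t$, such that $j+\sum k_a\leq s\leq dn$,
$$\Ext_{\A_*}^{j,t}\Bigl(\bigotimes_{a\in S}M(a,k_a)\Bigr)\neq0,\qquad\text{and}\qquad H^{t-s}(X)\neq0.$$
\end{prop}

\begin{proof}
Let $y=x_{L-m}$ and $e=|y|$. By Lemmas \ref{indices} and \ref{power}, $\mathcal P_m(y)$ is essential. We will factor this map.

Let $\C$ be the category whose objects are the elements of $Z_m$, and whose morphisms $\sigma\ra\tau$ are the $g\in G_m$ with $g\sigma\leq\tau$. As the action is free, $\C$ is equivalent to a finite category whose nerve is $|Z_m|/G_m$. So the derived limits $\lim^u_\C$ vanish for $u>(d-1)(n-1)$.

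By parts (i) and (ii) of Lemma \ref{heights}, there is a diagram of spectra $E$ on $\Delta\times\C$ given by
$$E^q(\sigma)=\Sigma^\infty\bigwedge_{v\in T_m}K^q_{c(\phi(\sigma,v))}.$$
The morphisms of $\C$ act by permutations and quotient maps. The class $x$ gives a map $X\ra\Omega K=\Tot K^\bullet$. Composing with diagonals, we obtain a map $X_+\ra\holim E$.

Write $y=\theta'x$. Let $K'$ be the standard model of $K(\Z/p,e+1)$, and let $K\ra K'$ be a based map whose loop map represents $\theta'$. Since $e\geq\kappa p^{L-m}$, the induced map $K^\bullet\ra K'^\bullet$ factors through $K^\bullet_{L-m}$. Let $J^\bullet$ be the cobar construction on the $H$--module $\Sigma^{e+1}H$, so that $J^q=(\Sigma^{e+1}H)^{\times q}$ and $\Omega^\infty J^\bullet\simeq K'^\bullet$. We get a map of diagrams $E\ra E'$, where
$$E'^q(\sigma)=(J^q)^{\otimes n}$$
and $\C$ acts by permuting the factors. The cohomotopy of $\pi_*J^\bullet$ is concentrated in cosimplicial degree $1$. By the Eilenberg--Zilber theorem, that of $\pi_*(J^\bullet)^{\otimes n}$ is concentrated in degree $n$, and $(\Sigma^eH)^{\otimes n}\ra\Tot(J^\bullet)^{\otimes n}$ is an equivalence. Therefore the composite
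$$X_+\ra\holim E\ra\holim E'\simeq F_{G_m}\bigl(|Z_m|_+,(\Sigma^eH)^{\otimes n}\bigr)$$
is $\mathcal P_m(y)$.

For any diagram $E$ on $\Delta\times\C$, let $W^\bullet(E)$ be the diagonal of the tricosimplicial spectrum
$$(q,j,u)\longmapsto\prod_{\sigma_0\ra\dots\ra\sigma_u}F\bigl(X_+,H^{\sm(j+1)}\sm E^q(\sigma_u)\bigr).$$
Here the $j$--direction is the Adams resolution, and the $u$--direction is the cosimplicial replacement of \cite{bk}. There is a natural map
$$F(X_+,\holim E)\ra\Tot W^\bullet(E).$$
It is an equivalence for the diagram $E'$, whose values are $H$--modules. The $E_2$--term of the Bousfield--Kan spectral sequence is $\pi^s\pi_*W^\bullet(E)$, which is the total cohomology of a triple complex.

For $E'$, take cohomology in the order $j,q,u$. This leaves only terms with $j=0$, $q=n$, and $u\leq(d-1)(n-1)$. So the $E_2$--term vanishes for $s>dn$, and the spectral sequence converges completely. It follows that $\mathcal P_m(y)$ has nonzero image in $\pi_0\Tot_{dn}W^\bullet(E')$. Thus our element of $\pi_0\Tot W^\bullet(E)$ has nonzero image in $\pi_0\Tot_{dn}W^\bullet(E)$. Considering the first stage of the tower at which it is nonzero, we find that
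$$\pi^s\pi_sW^\bullet(E)\neq0\quad\text{for some }s\leq dn.$$

The spectra $E^q(\sigma)$ are connective and of finite type, so
$$\pi_sF\bigl(X_+,H^{\sm(j+1)}\sm E^q(\sigma)\bigr)=\Hom_{\F}\bigl(\A^{\otimes j}\otimes H^*E^q(\sigma),\Sigma^sH^*(X)\bigr).$$
This is exact in $H^*E^q(\sigma)$. Taking cohomology in the order $q,j,u$, we conclude that
$$\Ext^j_\A\bigl(\pi_kH^*E^\bullet(\sigma),\Sigma^sH^*(X)\bigr)\neq0$$
for some $\sigma$ and some $j+k\leq s$.

Let $S=\{c(\phi(\sigma,v)):v\in T_m\}$. This has $n$ elements, by Lemma \ref{heights}(iii). By the Eilenberg--Zilber and K\"unneth theorems, $\pi_kH^*E^\bullet(\sigma)$ is the sum of the duals of the comodules $\bigotimes_{a\in S}M(a,k_a)$ with $\sum k_a=k$. One of these duals has a nonzero $\Ext^j$ into $\Sigma^sH^*(X)$, and for this one all $k_a\geq1$. The $j$th term of its minimal free resolution then has a generator in a degree $t$ with $H^{t-s}(X)\neq0$, as required.
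\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Say that a finite set $S$ of nonnegative integers \emph{$b$--fits} an integer $w$ if $w$ is a sum of at most $b$ powers of $p$, among which occur all the $p^a$ with $a\in S$.

\begin{lem}\label{count}
At most $\binom{b+n}{n}^2$ sets with $n$ elements $b$--fit a given $w$.
\end{lem}

\begin{proof}
Suppose that $S=\{a_1>\dots>a_n\}$ $b$--fits $w$, and carry out the addition in base $p$. The number of terms equals $\alpha(w)$ plus $p-1$ times the sum of the carries. So $w$ has at most $b$ nonzero digits, and there is a carry out of at most $b$ positions.

Let $f_i$ be the least position $\geq a_i$ at which $w$ has a nonzero digit. Each position in $[a_i,f_i)$ receives a contribution and has digit $0$, so there is a carry out of it. Let $g_i=\min(f_i,a_{i-1})-a_i$, where $a_0=\infty$. The intervals $[a_i,a_i+g_i)$ are disjoint, so $\sum g_i\leq b$.

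The sequences $(f_i)$ and $(g_i)$ determine $a_1,a_2,\dots$ in turn. The first is a monotone sequence in a fixed set with at most $b$ elements. The second consists of nonnegative integers with sum at most $b$. Each can be chosen in at most $\binom{b+n}n$ ways.
\end{proof}

Part (a) of the theorem is the case $l=0$ of part (b), so we prove the latter. We can take $X$ to be a CW complex, and replace it by its $|\theta x|$--skeleton. Then $\theta x$ is still nonzero, and the degrees in which $H^*(X)\neq0$ are exactly those being counted. Let $\nu$ be the number of values taken by $\lfloor h/p^l\rfloor$, as $h$ runs through these degrees. We must show that $\nu\geq2^{(L-l)/C}$.

This is clear if $l=L$. If $l<L$, the degrees $0$ and $|\theta x|$ show that $\nu\geq2$, which is enough when $L-l\leq C$. Otherwise, let $n=p^m$ be the largest power of $p$ such that
\begin{equation}\label{choice}
6000\,p^5d^6n\leq L-l.
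\end{equation}
Then $n>(L-l)/C$, and it suffices to show that $\nu\geq2^n$.

Let $B=10p^2d^2$. Call an $n$--element set $S$ of integers greater than $l$ \emph{visible} if it $Bn$--fits $h+r$ for some $h$ with $H^h(X)\neq0$ and some $0\leq r\leq2dn$.

\begin{lem}\label{many}
Let $c:\{0,\dots,pdn-1\}\ra\{l+1,\dots,L-m\}$ be strictly increasing. Then the image of $c$ contains a visible set.
\end{lem}

\begin{proof}
Take $S$, $j$, $k_a$, $s$, and $t$ as in Proposition \ref{detect}, and let $k=\sum k_a$. By Proposition \ref{pinned} and Theorem \ref{ext}, there is an $0\leq i\leq j$ such that $t+i-\kappa\sum_Sp^a$ is nonnegative, with digit sum at most
$$(4p+1)4dk+6p^2j\leq9p^2d(k+j)\leq9p^2d^2n.$$
As $\kappa\leq p^2d^2$, $S$ $Bn$--fits $t+i$. Finally, $t+i=(t-s)+(s+i)$, where $H^{t-s}(X)\neq0$ and $s+i\leq2dn$.
\end{proof}

\begin{lem}\label{few}
There are at most $\nu\,(27dB^2)^n$ visible sets.
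\end{lem}

\begin{proof}
If $S$ $Bn$--fits $w$ and $\min S>l$, then the translate $S-l$ $Bn$--fits $\lfloor w/p^l\rfloor$. Indeed, if $u$ of the terms are less than $p^l$, they contribute at most $u$ to $\lfloor w/p^l\rfloor$, and this contribution is a sum of at most $u$ ones.

The number $\lfloor(h+r)/p^l\rfloor$ takes at most $(2dn+1)\nu\leq(3d)^n\nu$ values. By Lemma \ref{count}, each value accounts for at most
$$\binom{(B+1)n}{n}^2\leq\bigl(\mathrm e(B+1)\bigr)^{2n}\leq(9B^2)^n$$
sets. The last inequality holds because $B\geq40$.
\end{proof}

Now let $\lambda=54dB^2=5400p^4d^5$. For $0\leq i<pdn$, choose $c(i)$ uniformly and independently from the $\lambda$ integers in the interval
$$\bigl(\,l+i\lambda,\ l+(i+1)\lambda\,\bigr].$$
By (\ref{choice}), $l+pdn\lambda\leq L-m$, so Lemma \ref{many} applies to every outcome. A given $n$--element set lies in the image of $c$ with probability at most $\lambda^{-n}$. Using Lemma \ref{few}, we get
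$$1\leq\nu\,(27dB^2)^n\lambda^{-n}=\nu\,2^{-n}.$$
This completes the proof of Theorem \ref{main}.

\appendix

\section{Proofs of the two algebraic lemmas}\label{lemmas}

\begin{proof}[Proof of Lemma \ref{primitives}]
The comodule $\Pi$ is dual to the module of indecomposables of $H^*(K)$. This module is the quotient of the free unstable module $F(d+1)\subset H^*(K)$ by the $p$th powers. It has a basis given by the admissible monomials of excess at most $d$, together with, when $p$ is odd, those of excess $d+1$ whose leftmost factor is $\beta$.

We use the description of excess in the Milnor basis \cite{kraines}. If $p=2$, the indecomposables are $\Sigma F(d)$. The dual of $F(d)$ is the span in $\Sigma^d\A_*$ of the products of $d$ of the elements $\xi_0=1,\xi_1,\xi_2,\dots$. This is $S^d(V)$.

If $p$ is odd, the dual of $F(d+1)$ is the span in $\Sigma^{d+1}\A_*$ of the monomials
$$\tau_0^\epsilon\,\tau_{a_1}\cdots\tau_{a_i}\,\xi_{b_1}\cdots\xi_{b_j},\qquad\epsilon+i+2j\leq d+1,$$
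where all $a$'s and $b$'s are positive. We claim that $\Pi$ is spanned by those with $i+2j\leq d$.

Let $r=d+1-\epsilon-i-2j$. Map the generator of $F(d+1)$ to the $r$--fold suspension of a product of $\epsilon+i$ generators of degree one and $j$ generators of degree two in $H^*(B\Z/p)^{\otimes(\epsilon+i+j)}$. Up to sign, our monomial is the functional that reads off the coefficient of a monomial in the polynomial generators. Its exponents are the $p^a$, the $p^b$, and also $1$ if $\epsilon=1$. This functional kills $p$th powers if $r>0$ or $\epsilon=1$, that is, if $i+2j\leq d$. Under Milnor's bijection, these monomials correspond to the admissible basis described above. This proves the claim.

As a $P_*$--comodule, the span of the $\tau_a$, $a\geq0$, is $\Sigma^{-1}V$, and the span of the $\xi_b$, $b\geq0$, is $\Sigma^{-2}V$. Filtering $\Pi$ by $i+j$ gives the stated quotients.
\end{proof}

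\begin{proof}[Proof of Lemma \ref{kernel}]
For a finite dimensional vector space $Y$, the stabilizer of $e_0$ in $GL(\langle e_0\rangle\oplus Y)$ is $U\rtimes GL(Y)$, where $U$ is the vector group $\Hom(Y,\langle e_0\rangle)$. Let $U_1$ be the Frobenius kernel of $U$. Its coordinate ring is the truncated symmetric algebra $\bar S(Y)$, so the groups
$$H^j\bigl(U_1;F(\langle e_0\rangle\oplus Y)\bigr)$$
are computed by the cobar complex with terms $\bar S(Y)^{\otimes j}\otimes F(\langle e_0\rangle\oplus Y)$. This is a direct sum of complexes of homogeneous strict polynomial functors of $Y$. Let $F_{j,k'}$ be the degree $k'$ part of its $j$th cohomology.

With trivial coefficients, $H^*(U_1)$ is generated by a copy of $Y$ in $H^1$ and, for odd $p$, a copy of $I^{(1)}(Y)$ in $H^2$. So $H^j(U_1)$ has degree at most $pj$ in $Y$. Filtering the coefficients by their degree in $Y$, we see that $F_{j,k'}=0$ for $k'>k+pj$.

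The group $U\rtimes GL(Y)$ acts on the cohomology of its normal subgroup $U_1$. The increasing filtration by degree in $Y$ is invariant, and $U$ acts trivially on the quotients. These are the $GL(Y)$--modules $F_{j,k'}(Y)$.

Now take $Y=\langle e_1,\dots,e_r\rangle$. The coaction of $\F[\xi_1,\dots,\xi_r]$ on $\langle e_0\rangle\oplus Y\subset V$ fixes $e_0$. Modulo $p$th powers it is given by
$$e_i\longmapsto1\otimes e_i+\xi_i\otimes e_0\qquad(i\geq1).$$
It thus identifies the Frobenius kernel of $\operatorname{Spec}\F[\xi_1,\dots,\xi_r]$ with $U_1$, compatibly with conjugation. Letting $r\to\infty$ gives the required filtration. Under this identification, $\xi_i$ corresponds to $e_i\in\bar S(Y)$. As $|\xi_i|=|e_i|-\kappa$ and $|e_0|=\kappa$, the $k'$th quotient is $F_{j,k'}(\Phi V)$ shifted in degree by $\kappa(k-k')$.

Finally, $F_{0,k}(Y)$ consists of the $z\in F(Y)\subset F(\langle e_0\rangle\oplus Y)$ that are fixed by $U_1$. Let $E_{ab}$ be the element of the Lie algebra $\mathfrak{gl}(\langle e_0\rangle\oplus Y)$ sending $e_b$ to $e_a$. For $a,b\geq1$, such a $z$ is killed by $E_{0b}$. It is killed by $E_{a0}$ and $E_{00}$, because it has degree zero in $e_0$. So it is killed by
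$$E_{ab}=[E_{a0},E_{0b}]+\delta_{ab}E_{00}.$$
Therefore the action of $GL(Y)$ on $F_{0,k}(Y)$ factors through the Frobenius map, and its matrix coefficients are $p$th powers of polynomials. When $\dim Y\geq k$, evaluation at $Y$ is an equivalence from functors of degree $k$ to polynomial representations of degree $k$ \cite[Thm.~3.2]{fs}, and likewise in lower degrees. The last statement of the lemma follows.
\end{proof}

\section{Growth, and the conjectures of Kuhn and Sullivan}\label{cors}

\begin{proof}[Proof of Corollary \ref{growth}]
Choose $x\in H^d(X)$ with $\A x$ infinite. Then $d\geq1$, and admissible monomials of arbitrarily large degree are nonzero on $x$. By Lemma \ref{indices}, they have arbitrarily large length. Deleting factors on the left, we obtain one of every length.

Given a large $D$, let $L=\lfloor\log_p(D/(d+1))\rfloor$, and take $\theta$ of length $L$ with $\theta x\neq0$. Then $|\theta x|\leq D$, so $\nu_X(D)\geq2^{L/C}$. Thus any $\epsilon<1/(C\log_2p)$ will do.
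\end{proof}

The module $F(d)$ is nonzero only in degrees that are sums of at most $2d$ powers of $p$. So if $H^*(X)$ is finitely generated over $\A$, then $\nu_X(D)$ is bounded by a power of $\log D$. By the corollary, $H^*(X)$ is locally finite, and hence finite. This recovers the conjecture of \cite{k1} at every prime.

\begin{proof}[Proof of Corollary \ref{sullivan}]
By Corollary \ref{growth}, $H^*(X)$ is locally finite. Lannes and Schwartz \cite{ls} proved that if a simply connected space $X$ has locally finite mod $p$ cohomology of finite type, then $\Map_*(B\Z/p,X)$ is weakly contractible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Let $x\in H^d(X)$, and suppose that $\theta x\neq0$ with $\theta$ admissible of length $L$. Then $L\leq C\log_2\nu$, and so
$$|\theta|<|\theta x|\leq(d+1)p^L\leq(d+1)\,\nu^{C\log_2p}.$$
The corollary follows, since the admissible monomials span $\A$.
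\end{proof}

\end{document}
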